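\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\re}{\mathrm{Re\,}}
\newcommand{\im}{\mathrm{Im\,}}
\newcommand{\tr}{\mathrm{tr\,}}
\newcommand{\DW}{\mathrm{DW}}

\begin{document}

\title{Long-time asymptotics for the return probability\\
of a domain wall in the XXZ spin chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the decay of the return probability of the domain wall state
in the XXZ chain with anisotropy $\cos\gamma$.
If $\gamma/\pi$ is rational, the nonlinear steepest descent method gives the
Gaussian law conjectured by St\'ephan, together with the power of $t$ in
front of it. If $\gamma/\pi$ is irrational, his exponential law holds
exactly when $\gamma/\pi$ is not exponentially well approximated by rationals.
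\end{abstract}

\tableofcontents
\bigskip
\hrule

\section{Introduction}

This article is concerned with the XXZ spin chain
\begin{equation}
 H=\sum_{x}\Bigl(S^1_xS^1_{x+1}+S^2_xS^2_{x+1}
   +\Delta\bigl(S^3_xS^3_{x+1}-\tfrac14\bigr)\Bigr),
 \qquad \Delta=\cos\gamma,\quad 0<\gamma<\pi,
 \label{eq:H}
\end{equation}
where $S^1_x,S^2_x,S^3_x$ are the spin-$1/2$ matrices at the site $x$.
In \textit{the domain wall state} $|\DW\rangle$ the spins are up for $x<0$
and down for $x\ge0$. We set
\[
 \mathcal Z(\tau)=\lim_{L\to\infty}\langle\DW|e^{\tau H}|\DW\rangle,
 \qquad \mathcal R(t)=|\mathcal Z(it)|^2,
\]
where the limit is taken along the chains $-L\le x<L$.
The quantity $\mathcal R(t)$ is \textit{the return probability},
or the Loschmidt echo.

If $\Delta=0$, the chain reduces to free fermions and
$\mathcal R(t)=e^{-t^2/4}$ (\cite{VSDH}).
For $\Delta\ne0$, St\'ephan expressed $\mathcal Z$ as a Fredholm
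determinant in \cite{St}. He evaluated it numerically and conjectured that
\begin{equation}
 -\log\mathcal R(t)\sim
 \begin{cases}
  \Bigl(\dfrac{m^2}{(m-1)^2}-1\Bigr)\dfrac{(t\sin\gamma)^2}{12}
   &\text{if $\gamma/\pi=p/m$ in lowest terms},\\[2mm]
  t\sin\gamma&\text{if $\gamma/\pi$ is irrational}.
 \end{cases}
 \label{eq:conj}
\end{equation}
The law of decay would thus be nowhere continuous in $\Delta$.
A similar dependence on $m$ occurs in a lower bound for the Drude weight
(\cite{PI}) and in the hydrodynamic prediction for the melting of the
domain wall (\cite{CDV}). Further exact formulas at finite time are given in
\cite{STW,St2}. The rigorous asymptotics of the related six-vertex
model (\cite{BF,BL}) concern positive weights, which correspond to real
$\tau$. For $1<p<m-1$, their formal continuation to $\tau=it$ does not even
give the rate in \eqref{eq:conj}. To our knowledge, \eqref{eq:conj} has not
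been proved for any $\Delta\ne0$.

We decide its validity for every $\gamma$. The precise statements are in
\S\ref{sec:main}. If $\gamma/\pi=p/m$, there exists $C>0$ such that
\[
 \mathcal R(t)=C\,t^{\frac16-\frac{(m-1)^2}{3m}}
 \exp\Bigl[-\Bigl(\frac{m^2}{(m-1)^2}-1\Bigr)\frac{(t\sin\gamma)^2}{12}\Bigr]
 \bigl(1+O(t^{-1/2})\bigr).
\]
If $\gamma/\pi$ is irrational, \eqref{eq:conj} holds if and only if the
denominators $k_n$ of its convergents satisfy $\log k_{n+1}=o(k_n)$.
So the second half of the conjecture is true for almost every $\gamma$
and false for a residual set of $\gamma$.

In the rational case we follow the scheme by which Yamane (\cite{Y})
applied the Deift-Zhou method (\cite{DZ}) to the Ablowitz-Ladik lattice.
The contour is divided at several saddle points, a different factorization
is used on each piece, and the saddle points contribute separately by
oscillating terms of order $t^{-1/2}$. Our problem has $m-2$ saddle points.
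The new ingredient is a chain of explicit factorizations built from the orbit
of the rotation by $p/m$. It is related to the factorization of
almost periodic triangular matrices (\cite{BKS}). Other devices are
borrowed: the modified phase function from \cite{DVZ}, the Airy model from
\cite{DKMVZ}, and the treatment of poles and the use of gamma functions from
the theory of discrete orthogonal polynomials (\cite{BKMM,WW}).
In the irrational case we estimate singular values instead.

We do not compute $C$. In the irrational case we obtain only the leading
order of $\log\mathcal R$, and the size of the remainder is left open.

\begin{remark}
The term $-1/4$ in \eqref{eq:H} is needed for the convergence of
$\mathcal Z$. It has no effect on $\mathcal R$.
\end{remark}

\section{An inverse problem for the domain wall}

Here we derive a determinant formula from a theorem of Borodin and
Olshanski and convert it into a Riemann-Hilbert problem.
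The letters $C$ and $c$ stand for positive constants which may depend on
$\gamma$, and $\sigma_3=\mathrm{diag}(1,-1)$.

The equation $-(xu')'+(x/4-1/2)u=zu$ has the solutions
\[
 \ell(z;x)=e^{-x/2}\,{}_1F_1(-z;1;x),\qquad
 \tilde\ell(z;x)=e^{-x/2}\,\Gamma(-z)\,\mathsf U(-z,1,x),
\]
where $\mathsf U$ is Tricomi's function. We write $u^\flat=x\,\partial_xu$.
The following facts are found in \cite[\S\S13.2, 13.4, 13.8(iii)]{DLMF}.
The Laguerre functions $\ell_k=\ell(k;\cdot)$, $k\ge0$, form an orthonormal
basis of $L^2(0,\infty)$. We have
$\ell^\flat\tilde\ell-\ell\tilde\ell^\flat=1$.
The only singularities of $\tilde\ell$ are simple poles at the integers
$z=k\ge0$, with residue $-\ell_k$. For $x>0$, the functions
$\tilde\ell\sin\pi z$ and $\tilde\ell^\flat\sin\pi z$ are of exponential type.
If $x>0$ is fixed and $\zeta=-z\to\infty$ in $|\arg\zeta|\le3\pi/4$, then
\begin{align}
 \ell&=\frac{e^{2\sqrt{x\zeta}}}{2\sqrt\pi(x\zeta)^{1/4}}
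  \Bigl[1+\Bigl(\frac x{12}-\frac12+\frac1{16x}\Bigr)\sqrt{x/\zeta}
  +O(\zeta^{-1})\Bigr],
 &\ell^\flat&\sim\sqrt{x\zeta}\,\ell,
 \label{eq:ell}\\
 \tilde\ell&\sim\sqrt\pi(x\zeta)^{-1/4}e^{-2\sqrt{x\zeta}},
 &\tilde\ell^\flat&\sim-\sqrt{x\zeta}\,\tilde\ell.
 \label{eq:elltilde}
\end{align}
Since $(|z|)_n/n!\le r^{-n}(1-r)^{-|z|}$, the power series of ${}_1F_1$ gives
\begin{equation}
 |\ell(z;x)|\le(1-r)^{-|z|}e^{x/r}\qquad(0<r<1).
 \label{eq:ellbound}
\end{equation}
In particular $\ell$ is $O(e^{C\sqrt{|z|}})$ for bounded $x$, and the same
argument applies to $\ell^\flat$.

Define $Z$ by $Z\ell_k=k\ell_k$. By the Hille-Hardy formula, $U=q^Z$ has the
kernel
\begin{equation}
 U(x,y)=\frac1{1-q}\exp\Bigl(-\frac{1+q}{1-q}\,\frac{x+y}2\Bigr)
 I_0\Bigl(\frac{2\sqrt{qxy}}{1-q}\Bigr)
 \label{eq:HH}
\end{equation}
for $|q|<1$. On compactly supported functions this remains true for $|q|=1$,
$q\ne1$, by strong convergence. Let $P$ be the projection onto
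$L^2(0,\rho)$ and $P^\perp=1-P$. Set
\[
 A=PUP\colon L^2(0,\rho)\to L^2(0,\rho),\qquad D(\rho)=\det(1-A).
\]

\begin{proposition}\label{prop:det}
If $q=e^{2i\gamma}$ and $\rho=t\sin\gamma>0$, then
$\mathcal Z(it)=e^{\rho/2}D(\rho)\ne0$.
\end{proposition}

\begin{proof}
The configurations obtained from $|\DW\rangle$ by exchanges of neighboring
spins correspond to Young diagrams. A diagram with $\mathsf c$ removable
boxes has $\mathsf c+1$ addable ones. The operator $H$ adds or removes a box
with amplitude $1/2$ and has the diagonal entry $-\Delta(2\mathsf c+1)/2$.
As $\mathsf c=O(\sqrt n)$ for diagrams with at most $n$ boxes, we have
$|\langle\DW|H^n|\DW\rangle|\le(C\sqrt n)^n$ for all $L$. This moment is a
polynomial in $\Delta$, independent of $L>n$. Hence $\mathcal Z$ exists and
is entire.

Let $0<q<1$ for the moment. Consider the exclusion process with right jump
rate $1$ and left jump rate $q$, in which exactly the negative sites are
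occupied initially. Let $\mathcal N$ be the number of particles in $x\ge0$ at
time $T$, and put $\rho=(1-q)T$. It is proved in \cite{BO} that
$\mathbb E\prod_{i\ge0}(1+sq^{\mathcal N+i})^{-1}$, $s>0$, is the
expectation of $\prod_k(1+sq^k)^{-1}$ over the determinantal process on
$\mathbb Z_{\ge0}$ with the kernel $\int_\rho^\infty\ell_j\ell_k\,dx$.
The latter expectation is $\det(1-sU(1+sU)^{-1}P^\perp)$.
Multiplying by $\det(1+sU)$, we get
\[
 \mathbb E\prod_{0\le i<\mathcal N}(1+sq^i)=\det(1+sA).
\]
Both sides are entire in $s$, and $s=-1$ gives
$\mathbb P(\mathcal N=0)=D(\rho)$.

The event $\mathcal N=0$ means that the diagram is empty. The generator has
the diagonal entry $-(\mathsf c+1)-q\mathsf c$, and a diagonal conjugation
turns it into $2\sqrt q\,H-(1-q)/2$ with $\Delta=(1+q)/(2\sqrt q)$.
Therefore $\mathbb P(\mathcal N=0)=e^{-\rho/2}\mathcal Z(2\sqrt q\,T)$.
With $v=q^{-1/2}$ and $\Delta=(v+v^{-1})/2$, this reads after scaling
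\[
 \mathcal Z(\tau)=e^{\tau(v-v^{-1})/4}
 \det\Bigl(1-\frac{v\tau}2e^{-\Delta\tau(x+y)/2}I_0(\tau\sqrt{xy})\Bigr)_{L^2(0,1)}.
\]
The Taylor coefficients in $\tau$ of both sides are Laurent polynomials in
$v$. So we may put $v=e^{-i\gamma}$ and $\tau=it$, which gives the formula.

If $Af=f$, then $Uf=f$ because $U$ is unitary. By \eqref{eq:HH} the function
$Uf$ is entire, and it vanishes for $x>\rho$. Hence $f=0$, and $D(\rho)\neq0$.
\end{proof}

From now on $q=e^{2i\gamma}$ and $\rho=t\sin\gamma$.
Let $\Lambda$ be the line $\re z=-1/2$ oriented downward and
$\sigma(z)=e^{2i\gamma z}/(e^{2\pi iz}-1)$. Away from the integers,
$\sigma=O(e^{-c|\im z|})$. If $f$ is analytic and $O(e^{C\sqrt{|z|}})$ in
$\re z\ge-1/2$, the residue theorem gives
\begin{equation}
 \int_\Lambda\sigma f\,dz
 =\lim_{\epsilon\downarrow0}\sum_{k\ge0}e^{-\epsilon k}q^kf(k).
 \label{eq:Abel}
\end{equation}
For example, $U(x,y)=\int_\Lambda\sigma(z)\ell(z;x)\ell(z;y)\,dz$.
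The next construction combines the Gelfand-Levitan equation with the
formalism of \cite{IIKS}.

\begin{proposition}\label{prop:RHP}
For each $\rho>0$ there is a meromorphic row vector
$\Psi(z)=(\Psi_1,\Psi_2)$ with the following properties.
\begin{enumerate}
\item[(i)] $\Psi_1$ is entire, $\Psi_2$ is analytic in $\re z<1$, and
$\Psi_2-W\Psi_1$ is analytic in $\re z>-1$, where
$W=(1-e^{2i\gamma z})/(1-e^{2\pi iz})$.
\item[(ii)] $\Psi=O(e^{C|z|})$ on the circles $|z|=k+1/2$, $k\in\mathbb N$.
\item[(iii)] As $\zeta=-z\to\infty$ in $|\arg\zeta|\le3\pi/4$, we have
$\zeta^{1/4}\Psi e^{-2\sqrt{\rho\zeta}\,\sigma_3}\to(1,-i)$ and
\begin{equation}
 \zeta^{1/4}e^{-2\sqrt{\rho\zeta}}\Psi_1
 =1+\Bigl(\frac\rho{12}-\frac12+\frac1{16\rho}-\frac{D'}D\Bigr)
 \sqrt{\rho/\zeta}+o(\zeta^{-1/2}).
 \label{eq:reconst}
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Set $g=(1-A)^{-1}U(\cdot,\rho)$, so that $D'/D=-g(\rho)$, and
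\[
 F(z)=\ell(z;\rho)+\int_0^\rho g(x)\ell(z;x)\,dx.
\]
Then
\begin{equation}
 \int_\Lambda\sigma(s)F(s)\ell(s;x)\,ds=U(x,\rho)+Ag(x)=g(x).
 \label{eq:g}
\end{equation}
For an entire $f=O(e^{C\sqrt{|z|}})$, put
$\mathcal C[f](z)=\int_\Lambda\sigma(s)f(s)(z-s)^{-1}ds$ to the left of
$\Lambda$. Its continuation to the right is the same integral plus
$2\pi i\sigma(z)f(z)$. So it has simple poles at the integers $k\ge0$ with
residue $q^kf(k)$, and $z\,\mathcal C[f](z)\to\int_\Lambda\sigma f$ in the
sector of (iii).

Below, $\ell$ and $\tilde\ell$ are evaluated at $x=\rho$. We insert
\eqref{eq:g} into the definition of $F$ and use
$(z-s)\int_0^\rho\ell(z;x)\ell(s;x)dx=\ell(z)\ell^\flat(s)-\ell^\flat(z)\ell(s)$.
This gives the first of the formulas
\[
 F=(1+\mathcal C[F\ell^\flat])\,\ell-\mathcal C[F\ell]\,\ell^\flat,\qquad
 G=(1+\mathcal C[F\ell^\flat])\,\tilde\ell-\mathcal C[F\ell]\,\tilde\ell^\flat,
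\]
and the second is the definition of $G$. Near $z=k\ge0$ write
$\tilde\ell=\ell/(k-z)+u$. Then $u$ is analytic and
$\ell^\flat u-\ell u^\flat=1$. Hence $G$ has at most a simple pole at $k$,
with residue $-(1-q^k)F(k)$. This proves (i) for
$\Psi=2\sqrt\pi\rho^{1/4}(F,\,G/2\pi i)$. The growth of $\ell$ and
$\tilde\ell$ gives (ii). Finally (iii) follows from \eqref{eq:ell},
\eqref{eq:elltilde} and $z\,\mathcal C[F\ell]\to g(\rho)$.
\end{proof}

\section{Main result}
\label{sec:main}

The first theorem is proved in \S\S\ref{sec:phase}--\ref{sec:reconst} and
the second in \S\ref{sec:irrational}.

\begin{theorem}\label{thm:rational}
Let $\gamma=\pi p/m$, where $p$ and $m$ are coprime and $0<p<m$. Set
\[
 h=\frac m{m-1},\qquad\kappa=\frac1{12}-\frac{(m-1)^2}{6m}.
\]
Then there is a complex constant $C_\gamma\ne0$ such that
\[
 \mathcal Z(it)=C_\gamma\,t^\kappa
 \exp\Bigl(-\frac{h^2-1}{24}(t\sin\gamma)^2\Bigr)\bigl(1+O(t^{-1/2})\bigr)
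 \quad\text{as }t\to\infty.
\]
\end{theorem}

\begin{theorem}\label{thm:irrational}
Let $\alpha=\gamma/\pi$ be irrational, let $k_n$ be the denominators of its
convergents, and set $\beta=\limsup_nk_n^{-1}\log k_{n+1}\in[0,\infty]$. Then
\[
 \limsup_{t\to\infty}\frac{\log\mathcal R(t)}{t\sin\gamma}=-1,\qquad
 \liminf_{t\to\infty}\frac{\log\mathcal R(t)}{t\sin\gamma}\le-1-\frac\beta2.
\]
We have $-\log\mathcal R(t)\sim t\sin\gamma$ if and only if $\beta=0$.
\end{theorem}

\begin{remark}
Neither $h$ nor $\kappa$ depends on $p$. For $m=2$ we have $\kappa=0$, in
accordance with $\mathcal R(t)=e^{-t^2/4}$. For $p=1$ the result agrees with
the formal continuation of the asymptotics for real $\tau$ discussed in
\cite{St}. The exponent $\beta$ also governs the decay of
$\prod_{k=1}^n|1-q^k|$ \textup{(\cite{HL})}.
\end{remark}

\section{The phase function and its saddle points}
\label{sec:phase}

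Until the end of \S\ref{sec:reconst} we assume $\gamma=\pi p/m$. Set
\[
 a=h^2\rho/4,\qquad\lambda=z/a,\qquad w=e^{2\pi iz/m},\qquad
 [m]=\frac{1-w^m}{1-w}.
\]
The large parameter is $a$, and $w^s$ means $e^{2\pi isz/m}$.
Notice that $W=(1-w^p)/(1-w^m)$. With principal branches, we define
\begin{align*}
 \varphi&=\int_0^\rho\sqrt{\frac{h^2}4-\frac zx}\,dx
 =\frac{2a}h\Bigl[\sqrt{1-\lambda}-\lambda\log(1+\sqrt{1-\lambda})
 +\frac\lambda2\log(-\lambda)\Bigr],\\
 M&=(1-\lambda)^{-\sigma_3/4}\begin{bmatrix}1&-i\\1&i\end{bmatrix}.
\end{align*}
For fixed $\rho$ we have
\begin{equation}
 \varphi=2\sqrt{\rho\zeta}+\frac{h^2\rho}{12}\sqrt{\rho/\zeta}+O(\zeta^{-3/2}).
 \label{eq:phiinfty}
\end{equation}
Let $\eta$ be obtained from $\varphi$ by replacing $\log(-\lambda)$ with
$\log\lambda$. Then
\begin{align}
 &e^\varphi=e^\eta w^{\mp(m-1)/2}\qquad(\pm\im\lambda>0),
 \label{eq:phieta}\\
 &\eta=\frac{2a}h\int_\lambda^1\mathrm{artanh}\sqrt{1-s}\,ds
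 =\frac{4a}{3h}(1-\lambda)^{3/2}\Bigl(1+\frac{1-\lambda}5+\cdots\Bigr).
 \label{eq:eta}
\end{align}
In particular $\eta>0$ on $[0,1)$.

We denote by $\varphi_+$ and $M_+$ the continuations of $\varphi$ and $M$ from
the upper half-plane, across $(0,1)$ or $(1,\infty)$ as the case may be.
Below $(1,\infty)$ we have
\begin{equation}
 \varphi_+=-\varphi,\qquad M_+=MJ,\qquad
 J=\begin{bmatrix}0&1\\-1&0\end{bmatrix}.
 \label{eq:below}
\end{equation}
On $(1,\infty)$ the function $\varphi_+$ is purely imaginary, and
\[
 -2\frac{d\varphi_+}{dz}=\frac{2\pi i}m\,\nu(\lambda),\qquad
 \nu(\lambda)=\frac{2(m-1)}\pi\arcsin\lambda^{-1/2}.
\]
For $\re\lambda>1$, let $\hat\nu(\lambda)$ be the mean of $\re\nu$ over the
segment from $\re\lambda$ to $\lambda$. Then
\begin{equation}
 |e^{-2\varphi_+}|=|w|^{\hat\nu},\qquad0<\hat\nu<m-1.
 \label{eq:sign}
\end{equation}
On $(1,\infty)$, $\nu$ decreases from $m-1$ to $0$ with $\nu'<0$. So for
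$1\le j\le m-2$ the exponent of $w^je^{2\varphi_+}$ has a nondegenerate saddle
point $S_j$, given by $\nu(S_j)=j$. We have
\begin{equation}
 S_j=\sin^{-2}\frac{\pi j}{2(m-1)},\qquad
 w^je^{2\varphi_+}\big|_{S_j}=e^{-i\omega_j\rho},\quad
 \omega_j=h\sqrt{S_j-1}.
 \label{eq:omega}
\end{equation}
Notice that $S_1>\dots>S_{m-2}>1$, so the $\omega_j$ are positive and distinct.

\section{Factorizations between the saddle points}

Let $\langle k\rangle\in\{0,\dots,m-1\}$ be the residue of $k$ modulo $m$.
For $0\le j\le m-2$, let $K_j$ and $K'_j$ be the least positive integers with
\[
 e_j:=\langle K_jp\rangle>j,\qquad e_j':=\langle-K'_jp\rangle>j.
\]
They exist and are less than $m$. Set
\[
 b_j=\sum_{0\le k<K_j}w^{\langle kp\rangle},\quad
 b'_j=\sum_{0\le k<K'_j}w^{-\langle-kp\rangle},\quad
 B_j=\begin{bmatrix}
  \dfrac{1-w^{m-e_j'}}{1-w^m}&\dfrac{w^{e_j}-w^m}{1-w^m}\\[3mm]-b_j'&b_j
 \end{bmatrix}.
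\]
Here $b_j$ and $b_j'$ are polynomials in $w$ and $w^{-1}$ respectively, with
constant term $1$. We denote their degrees by $n_j$ and $n_j'$. Both are at
most $j$. Let $E_{12}$ and $E_{21}$ be the off-diagonal matrix units.

\begin{lemma}\label{lem:B}
\begin{enumerate}
\item[(i)] $\Psi B_j$ is analytic in $\re z>-1$, and $\det B_j=1$.
\item[(ii)] For $1\le j\le m-2$, at most one of $e_{j-1}$ and $e'_{j-1}$ equals
$j$. We have $B_j=B_{j-1}(I-w^{\varsigma_jj}N_j)$, where
\[
 (\varsigma_j,N_j)=\begin{cases}
  (1,E_{12})&\text{if }e_{j-1}=j,\\
  (-1,E_{21})&\text{if }e'_{j-1}=j,\\
  (1,0)&\text{otherwise}.\end{cases}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Modulo $1-w^m$ we have the telescoping identities
$(1-w^p)b_j\equiv1-w^{e_j}$ and $(1-w^p)b'_j\equiv1-w^{m-e_j'}$.
Hence $(I+WE_{12})B_j$ is a Laurent polynomial in $w$, and
Proposition~\ref{prop:RHP}(i) gives the analyticity. The Laurent polynomial
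$\det B_j$ tends to $1$ both as $w\to0$ and as $w\to\infty$, so it equals $1$.

(ii) Suppose $e_{j-1}=e'_{j-1}=j$. The orbit $\langle kp\rangle$ stays in
$[0,j]$ until it reaches $j$. After that it takes the values
$j-\langle-kp\rangle\in[0,j]$, $0\le k\le K'_{j-1}$, and comes back to $0$.
This is impossible, since it must visit $m-1>j$.

If $e_{j-1}>j$, the second columns of $B_{j-1}$ and $B_j$ coincide. If
$e'_{j-1}>j$, the first columns coincide. Now let $e_{j-1}=j$. By the proof of
(i), $B_j=B_{j-1}(I+fE_{12})$ with a Laurent polynomial $f$. The $(1,2)$ entry
shows $f\sim-w^j$ as $w\to0$, and the $(2,2)$ entry shows $f=O(w^j)$ as
$w\to\infty$. Hence $f=-w^j$. If $e'_{j-1}=j$, then $B_j=B_{j-1}(I+fE_{21})$.
The $(1,1)$ entry shows $f\sim-w^{-j}$ at $\infty$, and the $(2,1)$ entry shows
$f=O(w^{-j})$ at $0$. Hence $f=-w^{-j}$.
\end{proof}

Since $e_{m-2}=e'_{m-2}=m-1$, the first row of $B_{m-2}$ is $(1,w^{m-1})/[m]$.
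We write $b=b_{m-2}$, $b'=b'_{m-2}$ and end the chain with
\begin{equation}
 B_{m-1}:=B_{m-2}(I-w^{m-1}E_{12})
 =\begin{bmatrix}1/[m]&0\\-b'&[m]\end{bmatrix}.
 \label{eq:Blast}
\end{equation}
Lemma~\ref{lem:B}(i) holds for this matrix as well.

\section{A Riemann-Hilbert problem without poles}

We work in the $\lambda$-plane. Fix $\lambda_*>1$ such that $|\nu|\le1/2$ for
$\re\lambda\ge\lambda_*$. Then fix a small $\varepsilon>0$, independent of $a$.
Let $\Omega_\infty$ be the exterior of the region
\[
 \re\lambda>-\varepsilon,\qquad
 |\im\lambda|<\varepsilon+\max(0,\re\lambda-\lambda_*).
\]
From this region we remove the squares $Q_0$ and $Q_1$ of side $2\varepsilon$
centered at $0$ and $1$. We cut the rest along the segments
$\Sigma_j\subset S_j+e^{i\varsigma_j\pi/4}\mathbb R$, oriented upward.
The resulting cells are called $\Omega_0,\dots,\Omega_{m-1}$ from right to left.
Thus $\Sigma_j$ has $\Omega_j$ on its left and $\Omega_{j-1}$ on its right, and
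$\Omega_{m-1}$ lies between the squares. Set
\[
 \Phi_\infty=Me^{\varphi\sigma_3}\ \text{ in }\Omega_\infty,\qquad
 \Phi_j=M_+e^{\varphi_+\sigma_3}B_j^{-1}\ \text{ in }\Omega_j.
\]
Then $\Psi\Phi_\infty^{-1}$ and $\Psi\Phi_j^{-1}$ are analytic in their regions.

\begin{lemma}\label{lem:jumps}
On the upper and lower sides of each $\Omega_j$, we have
$\Phi_\infty\Phi_j^{-1}=I+O(e^{-ca\sqrt{1+|\lambda|}})$. On $\Sigma_j$,
\begin{equation}
 \Phi_j\Phi_{j-1}^{-1}=M_+(I+\theta_jN_j)M_+^{-1},\quad
 \theta_j=(w^je^{2\varphi_+})^{\varsigma_j},\quad
 |\theta_j|\le e^{-ca|\lambda-S_j|^2}.
 \label{eq:theta}
\end{equation}
\end{lemma}

\begin{proof}
Near $S_j$ we have $\hat\nu=\nu(\re\lambda)+O(|\im\lambda|^2)$. So on
$\Sigma_j$ the ratio $\varsigma_j(j-\hat\nu)/\im\lambda$ is bounded below by a
positive constant. Lemma~\ref{lem:B}(ii) and \eqref{eq:sign} now give
\eqref{eq:theta}.

Let $j\le m-2$. On the upper side, $w$ is exponentially small and
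\[
 M^{-1}\Phi_\infty\Phi_j^{-1}M=e^{\varphi\sigma_3}B_je^{-\varphi\sigma_3}
 =I+O\bigl(|w|+|w|^{e_j-\hat\nu}+|w|^{\hat\nu-n_j'}\bigr).
\]
On the lower side, $w^{-1}$ is exponentially small and \eqref{eq:below} gives
\begin{align*}
 M^{-1}\Phi_\infty\Phi_j^{-1}M
 &=e^{-\varphi_+\sigma_3}B_je^{-\varphi_+\sigma_3}J^{-1}\\
 &=I+O\bigl(|w|^{-1}+|w|^{\hat\nu-e'_j}+|w|^{n_j-\hat\nu}\bigr).
\end{align*}
So we need $n_j'<\hat\nu<e_j$ above and $n_j<\hat\nu<e_j'$ below.
Both conditions hold where $j<\hat\nu<j+1$. This covers everything except the
short pieces which overhang a saddle point $S_k$, and on these $\hat\nu$ is
close to $k$.

If $\varsigma_k=1$, the overhanging pieces belong to the upper side of
$\Omega_k$ and the lower side of $\Omega_{k-1}$. The first columns of $B_k$ and
$B_{k-1}$ coincide, so $n'_k\le k-1$ and $e'_{k-1}\ge k+1$, as required.
If $\varsigma_k=-1$, they belong to the lower side of $\Omega_k$ and the upper
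side of $\Omega_{k-1}$. The second columns coincide, so $n_k\le k-1$ and
$e_{k-1}\ge k+1$. On the unbounded parts we have
$c|\lambda|^{-1/2}\le\hat\nu\le1/2$, and the conjugation by $M$ costs only a
factor $O(|\lambda|^{1/2})$.

Let $j=m-1$. By \eqref{eq:phieta} and \eqref{eq:Blast}, the matrix
$M^{-1}\Phi_\infty\Phi_{m-1}^{-1}M$ is $I+O(|w|^{\pm1}+|e^{-2\eta}|)$ on
$\im\lambda=\pm\varepsilon$. On these sides $|\arg(1-\lambda)|\le\pi/4$, so
\eqref{eq:eta} gives $\re\eta\ge ca$.
\end{proof}

\section{Localization}

We define a matrix $\Phi_{\rm in}$ near each of the points $S_j$, $1$ and $0$.
On the boundary of such a neighborhood, $\Phi_{\rm out}$ denotes the one of
$\Phi_\infty,\Phi_0,\dots,\Phi_{m-1}$ which lives on the other side.

\subsection{The saddle points}

In the disc $|\lambda-S_j|<\varepsilon/2$, set
\[
 \Phi_{\rm in}=M_+(I-c_jN_j)M_+^{-1}\Phi_k\ \text{ in }\Omega_k\ (k=j-1,j),
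 \qquad c_j(\lambda)=\frac1{2\pi i}\int_{\Sigma_j}\frac{\theta_j(s)\,ds}{s-\lambda}.
\]
By the Plemelj formula, \eqref{eq:theta} and $N_j^2=0$, this matrix has no jump
on $\Sigma_j$. Hence $\Psi\Phi_{\rm in}^{-1}$ is analytic in the disc.
Laplace's method and \eqref{eq:omega} give, on the circle,
\begin{equation}
 \Phi_{\rm in}\Phi_{\rm out}^{-1}
 =I+\frac{C_je^{-i\varsigma_j\omega_j\rho}}{a^{1/2}(\lambda-S_j)}M_+N_jM_+^{-1}
 +O(a^{-3/2}),
 \label{eq:matchS}
\end{equation}
where $C_j\in\mathbb C$ is independent of $a$. The estimate is uniform up to
$\Sigma_j$, since $\theta_j$ is analytic and exponentially small near the
crossing points.

\subsection{The point $\lambda=1$}

By \eqref{eq:eta}, $\xi=(3\eta/2)^{2/3}$ is a conformal coordinate on $Q_1$,
positive for $\lambda<1$. Put $u_\pm=\sqrt\pi(\mathrm{Bi}\pm i\,\mathrm{Ai})$ and
\[
 \Phi_{\rm in}=\Bigl(\frac\xi{1-\lambda}\Bigr)^{\sigma_3/4}
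 \begin{bmatrix}u_+(\xi)&u_-(\xi)\\u_+'(\xi)&u_-'(\xi)\end{bmatrix}
 w^{-(m-1)\sigma_3/2}B_{m-2}^{-1}.
\]
Then $\Psi\Phi_{\rm in}^{-1}$ is analytic in $Q_1$. According to
\cite[\S9.7]{DLMF},
\begin{align*}
 \begin{bmatrix}u_\pm\\u'_\pm\end{bmatrix}
 &=e^\eta\xi^{-\sigma_3/4}
 \begin{bmatrix}1+5/(72\eta)+O(\eta^{-2})\\1-7/(72\eta)+O(\eta^{-2})\end{bmatrix}
 &&(|\arg\xi\pm2\pi/3|<\pi),\\
 \begin{bmatrix}u_--u_+\\u_-'-u_+'\end{bmatrix}
 &=ie^{-\eta}\xi^{-\sigma_3/4}
 \begin{bmatrix}-1+5/(72\eta)+O(\eta^{-2})\\1+7/(72\eta)+O(\eta^{-2})\end{bmatrix}
 &&(|\arg\xi|<\pi),
\end{align*}
uniformly in closed subsectors. We claim that on $\partial Q_1$
\begin{equation}
 \Phi_{\rm in}\Phi_{\rm out}^{-1}=I+\frac1{72\eta}
 \begin{bmatrix}0&5(1-\lambda)^{-1/2}\\-7(1-\lambda)^{1/2}&0\end{bmatrix}
 +O(a^{-2}).
 \label{eq:match1}
\end{equation}
The correction term is meromorphic in $Q_1$.

On the right side of the square, we use the expansion of $u_+$ with $\arg\xi$
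near $-\pi$ and that of $u_-$ with $\arg\xi$ near $\pi$.
On the left side, \eqref{eq:Blast} replaces the pair $(u_+,u_-)$ by
$(u_+,u_--u_+)$, and both expansions apply because $|\arg\xi|<\pi/3$.
For the two remaining sides, observe that the first row of $\Phi_{\rm in}$
without its diagonal prefactor is
\[
 \Bigl(w^{-(m-1)/2}b\,u_++w^{(m-1)/2}b'u_-,\ \
 \frac{w^{(m-1)/2}}{[m]}(u_--u_+)\Bigr).
\]
The second row has $u'_\pm$ in place of $u_\pm$. On $\im\lambda=\pm\varepsilon$
the displayed row equals
\[
 \Bigl[(u_\pm,\ u_--u_+)+O\bigl(|w|^{\pm1}(|u_+|+|u_-|)\bigr)\Bigr]
 w^{\mp(m-1)\sigma_3/2}.
\]
Here $|w|^{\pm1}=e^{-2\pi\varepsilon a/m}$, whereas
$|\eta|\le C\varepsilon^{3/2}a$ with $C$ independent of $\varepsilon$.
So the $O$-term makes an exponentially small contribution, and
\eqref{eq:phieta} gives \eqref{eq:match1}.

\subsection{The origin}

Let $\Gamma^*(\zeta)=(2\pi)^{-1/2}\Gamma(\zeta)\zeta^{1/2-\zeta}e^\zeta$ and
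$\delta(z)=\Gamma^*(-z)/\Gamma^*(-z/m)$. Stirling's formula and the reflection
formula give
\begin{align}
 &\log\delta(z)=\frac{m-1}{12z}+O(z^{-3})&&(|\arg(-z)|\le3\pi/4),
 \label{eq:Stirling}\\
 &[m]\,\delta(z)\delta(-z)=1&&(\im z>0).
 \label{eq:reflection}
\end{align}
The terms containing $z\log(-z)$ cancel in $\delta e^{-\varphi}$. This function
is therefore meromorphic in $Q_0$. It has no zeros, and it has simple poles
exactly at the positive integers $z$ not divisible by $m$. Define
$\Phi_{\rm in}$ in $Q_0$ by
\[
 \Phi_{\rm in}^{-1}=B_{m-1}\bigl([m]\delta e^{-\varphi}\bigr)^{\sigma_3}M^{-1}
 =(I-[m]b'E_{21})\bigl(\delta e^{-\varphi}\bigr)^{\sigma_3}M^{-1}.
\]
The first expression shows that $\Psi\Phi_{\rm in}^{-1}$ is analytic for
$\re z>-1$. The second shows the same for $\re z<1$.

On the right side of $Q_0$, \eqref{eq:reflection} implies
$\Phi_{\rm in}\Phi_{m-1}^{-1}=M\delta(-z)^{\sigma_3}M^{-1}$. On the other sides,
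\[
 \Phi_{\rm in}\Phi_\infty^{-1}
 =M\delta(z)^{-\sigma_3}(I+[m]b'e^{-2\varphi}E_{21})M^{-1}.
\]
There $[m]b'=O(e^{2\pi\varepsilon a})$ and $\re\varphi\ge a/h$. By
\eqref{eq:Stirling} we obtain, on the whole of $\partial Q_0$,
\begin{equation}
 \Phi_{\rm in}\Phi_{\rm out}^{-1}=I-\frac{m-1}{12a\lambda}
 \begin{bmatrix}0&(1-\lambda)^{-1/2}\\(1-\lambda)^{1/2}&0\end{bmatrix}
 +O(a^{-2}).
 \label{eq:match0}
\end{equation}

\section{Reconstruction}
\label{sec:reconst}

\subsection{A problem with small jumps}

Let $\Phi$ be $\Phi_{\rm in}$ in the discs and the squares, and $\Phi_\infty$ or
$\Phi_j$ elsewhere. Then $\det\Phi=2i$. The vector $\Psi\Phi^{-1}$ is analytic
off a contour $\Sigma$ which does not depend on $a$. Its jump matrix $v$ is the
ratio of the two values of $\Phi$ on $\Sigma$. It is analytic near each arc, and
its cyclic product at each vertex is $I$. By Lemma~\ref{lem:jumps},
\eqref{eq:matchS}, \eqref{eq:match1} and \eqref{eq:match0}, we have
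$v-I=O(a^{-1/2})$ in $L^1\cap L^\infty(\Sigma)$, with rapid decay at infinity.

Let $C_-$ be the boundary value of the Cauchy integral from the minus side of
$\Sigma$. For large $a$, the equation $\mu=I+C_-(\mu(v-I))$ is solved by a
Neumann series, and
\[
 Y(\lambda)=I+\frac1{2\pi i}\int_\Sigma\frac{\mu(s)(v(s)-I)}{s-\lambda}\,ds
\]
has the jump $v$. It is bounded, has determinant $1$ and tends to $I$ at
infinity (\cite[\S7]{DKMVZ}). As $\lambda\to-\infty$,
\[
 Y=I+Y_1/\lambda+o(1/\lambda),\qquad
 Y_1=-\frac1{2\pi i}\int_\Sigma\mu(v-I)\,ds.
\]

\begin{proposition}\label{prop:Dprime}
For large $\rho$ we have
\[
 \frac{D'}D=-\frac{h^2-1}{12}\rho-\frac12+\frac1{16\rho}+\frac h2(Y_1)_{12}.
\]
\end{proposition}

\begin{proof}
Fix $\rho$. The vector $a^{1/4}\Psi\Phi^{-1}Y^{-1}$ is entire, and
Proposition~\ref{prop:RHP}(ii) shows that it is of exponential type.
Near infinity, the sector $|\arg(-\lambda)|\le3\pi/4$ lies in $\Omega_\infty$.
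In this sector the vector tends to $(1,0)$, by Proposition~\ref{prop:RHP}(iii)
and \eqref{eq:phiinfty}. The complementary sector has opening $\pi/2$. By the
Phragm\'en-Lindel\"of and Liouville theorems, $a^{1/4}\Psi=(1,0)Y\Phi$.
In particular
\[
 \zeta^{1/4}e^{-\varphi}\Psi_1=1-(Y_1)_{12}\sqrt{a/\zeta}+o(\zeta^{-1/2})
 \quad\text{as }\zeta\to+\infty.
\]
Compare this with \eqref{eq:reconst} and \eqref{eq:phiinfty}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rational}}

Orient the circles and the squares clockwise, so that
$v=\Phi_{\rm in}\Phi_{\rm out}^{-1}$ on them. Up to $O(a^{-3/2})$, $Y_1$ is the
sum of the terms of the Neumann series which are linear or quadratic in $v-I$.

The linear term is the sum of the residues of the corrections in
\eqref{eq:matchS}, \eqref{eq:match1} and \eqref{eq:match0}. By \eqref{eq:eta},
the $(1,2)$ entries of the last two residues are $h/(96a)$ and $-(m-1)/(12a)$.
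In the quadratic term only \eqref{eq:matchS} matters. It yields constant
multiples of $a^{-1}e^{-i(\varsigma_j\omega_j+\varsigma_k\omega_k)\rho}$.
None of these frequencies vanishes, because the $\omega_j$ are positive and
distinct. Since
\[
 \frac1{16\rho}+\frac h{2a}\Bigl(\frac h{96}-\frac{m-1}{12}\Bigr)=\frac\kappa\rho,
\]
Proposition~\ref{prop:Dprime} becomes
\[
 \frac{D'}D=-\frac{h^2-1}{12}\rho-\frac12+\frac\kappa\rho
 +\frac{T_1(\rho)}{\rho^{1/2}}+\frac{T_2(\rho)}\rho+O(\rho^{-3/2}).
\]
Here $T_1$ and $T_2$ are finite linear combinations of exponentials
$e^{i\omega\rho}$ with real $\omega\ne0$. The integrals of the last three terms
from $\rho$ to $\infty$ converge and are $O(\rho^{-1/2})$. Integrating and
applying Proposition~\ref{prop:det}, we obtain the theorem.

\section{The irrational case}
\label{sec:irrational}

Now $\alpha=\gamma/\pi$ is irrational and $\rho$ is large.
The trace norm is denoted by $\|\cdot\|_1$.

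\subsection{Traces}

\begin{lemma}\label{lem:trace}
We have $\|A\|_1\le C\rho$. For each fixed $r\in(0,1)$,
$\log|\det(1-rA)|=o(\rho)$.
\end{lemma}

\begin{proof}
Up to unimodular factors depending on one variable, $U(x,y)$ is a constant
times $J_0(\sqrt{xy}/\sin\gamma)$. If $j\ge C\rho$, truncation of the Taylor
series approximates $A$ within $2^{-j}$ by an operator of rank at most $j$.
Since $\|A\|\le1$, we get $\|A\|_1\le C\rho$.

The shift $V\ell_k=\ell_{k+1}$ satisfies $UV=qVU$. It is given by
$Vf(x)=f(x)-\int_0^xe^{(y-x)/2}f(y)dy$. So $PV=PVP=:T$, and $P^\perp VP$ has
rank one. On $L^2(0,\rho)$, each of the operators
\begin{gather*}
 1-T^*T=PV^*P^\perp VP,\qquad1-TT^*=P(1-VV^*)P,\\
 qTA-AT=PUP^\perp VP
\end{gather*}
has rank and norm at most $1$. Hence $\|q^nTA^n-A^nT\|_1\le n$.
Multiplying by $T^*$ and taking traces, we find
$|1-q^n|\,|\tr A^n|\le n+2$. We also have $|\tr A^n|\le C\rho$ for all $n\ge1$.
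Therefore $\rho^{-1}\sum_nr^n\tr A^n/n\to0$ by dominated convergence.
\end{proof}

\subsection{Small singular values}

Let $s_0\le s_1\le\cdots$ be the min-max values of $|1-A|$, counted from the
bottom.

\begin{lemma}\label{lem:sing}
There is a constant $C_0$ with the following property. Let
$N=\lceil C_0\rho\rceil$, let $d_1\le\dots\le d_N$ be the numbers $|1-q^k|$,
$1\le k\le N$, in increasing order, and put $d_j=2$ for $j>N$. Then
\[
 s_0\ge c\,d_1^2e^{-\rho},\qquad s_j\ge c\,d_j^2\quad(j\ge1).
\]
\end{lemma}

\begin{proof}
Let $f=\sum f_k\ell_k\in L^2(0,\rho)$ have norm $1$. We have
\[
 \|(1-A)f\|\ge\mathcal E:=\re\langle(1-A)f,f\rangle
 =\frac12\sum_k|1-q^k|^2|f_k|^2.
\]
First we control the coefficients with large $k$. With $n=\lceil\rho\rceil$ and
$0<\epsilon<1$, set
\[
 \chi(z)=\frac1{(n-1)!}\int_0^{\epsilon z}s^{n-1}e^{-s}ds.
\]
This function is polynomially bounded in $\re z\ge-1/2$. We have
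$0\le\chi(k)\le1$, and Markov's inequality gives $\chi(k)\ge1/2$ for
$k\ge2n/\epsilon$. By \eqref{eq:Abel}, $P\chi(Z)UP$ has the kernel
$\int_\Lambda\sigma(z)\chi(z)\ell(z;x)\ell(z;y)dz$.

Choose $c_0>0$ with $\sigma=O(e^{-4c_0|z|})$ on $\Lambda$. On this line,
\[
 |\chi(z)|\le2|\epsilon z|^n/n!\le2(\epsilon/c_0)^ne^{c_0|z|}.
\]
By \eqref{eq:ellbound}, $|\ell(z;x)|\le e^{c_0|z|+C\rho}$ for $x\le\rho$.
Hence $\|P\chi(Z)UP\|\le e^{C\rho}(\epsilon/c_0)^n$, where $C$ is independent
of $\epsilon$. We fix $\epsilon$ so small that this is at most $e^{-2\rho}/2$,
and put $C_0=4/\epsilon$. Then
\[
 \sum_{k>N}|f_k|^2\le2\sum_k\chi(k)|f_k|^2
 \le2\mathcal E+2\re\langle\chi(Z)Uf,f\rangle\le2\mathcal E+e^{-2\rho}.
\]

Let $1\le j\le N+1$. Suppose that $f_k=0$ for $k=0$ and for the $j-1$ indices
corresponding to $d_1,\dots,d_{j-1}$. Then
$1-e^{-2\rho}\le(2d_j^{-2}+2)\mathcal E$. The min-max principle gives the bound
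for $s_j$, and larger $j$ follow by monotonicity.
For an arbitrary $f$ we have $|f_0|^2\le\|P\ell_0\|^2=1-e^{-\rho}$. Hence
$e^{-\rho}-e^{-2\rho}\le(2d_1^{-2}+2)\mathcal E$, which gives the bound for $s_0$.
\end{proof}

For an invertible operator $T$ with $1-T$ of trace class and $0<\mu<1/2$, set
\[
 \mathcal D_\mu(T)=\tr\log\max(|T|,\mu)
 =\log|\det T|+\sum_{s<\mu}\log(\mu/s),
\]
where $s$ runs over the eigenvalues of $|T|$. For matrices, Mirsky's inequality
(\cite{Mi}) bounds the $\ell^1$ distance between the ordered singular values by
the distance in trace norm. By finite rank approximation it implies
\begin{equation}
 |\mathcal D_\mu(T)-\mathcal D_\mu(T')|\le\mu^{-1}\|T-T'\|_1.
 \label{eq:Mirsky}
\end{equation}

\begin{lemma}\label{lem:reg}
$\displaystyle\lim_{\mu\to0}\limsup_{\rho\to\infty}
\rho^{-1}|\mathcal D_\mu(1-A)|=0$.
\end{lemma}

\begin{proof}
Put $r=1-\mu^2$. By \eqref{eq:Mirsky}, replacing $A$ with $rA$ changes
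$\mathcal D_\mu$ by at most $C\mu\rho$. We have $|1-rA|\ge\mu^2$. The number of
its eigenvalues below $\mu$ is at most $\#\{j;\,s_j<2\mu\}$. For small $\mu$ and
large $\rho$, this is at most $C\sqrt\mu\,\rho$, by Lemma~\ref{lem:sing} and the
equidistribution of $q^k$. Thus
\[
 0\le\mathcal D_\mu(1-rA)-\log|\det(1-rA)|\le C\rho\sqrt\mu\log(1/\mu),
\]
and Lemma~\ref{lem:trace} completes the proof.
\end{proof}

\subsection{Bounds from below and from above}

We write $\|x\|$ for the distance from $x\in\mathbb R$ to $\mathbb Z$, so that
$4\|k\alpha\|\le|1-q^k|\le2\pi\|k\alpha\|$. We shall use the classical
inequalities $\|k\alpha\|>1/(2k_n)$ for $0<|k|<k_n$ and
$\|k_n\alpha\|<1/k_{n+1}$.

\begin{proposition}\label{prop:lower}
If $\beta=0$, then $\log|D|\ge-\rho-o(\rho)$. For any $\beta$, the same bound
holds along those $\rho\to\infty$ for which $N+1$ is one of the $k_n$.
\end{proposition}

\begin{proof}
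In both situations $\log d_1=o(\rho)$. By Lemma~\ref{lem:sing}, for small $\mu$,
\[
 \log|D|\ge\mathcal D_\mu(1-A)-\rho-o(\rho)
 -C\sum_{1\le k\le N,\ \|k\alpha\|\le C\sqrt\mu}\log\frac1{\|k\alpha\|}.
\]
Choose $n$ with $k_n\le N+1<k_{n+1}$. Divide $\{0,\dots,N\}$ into at most
$2(N+1)/k_n$ blocks of at most $k_n$ consecutive integers. Within a block, the
points $k\alpha\bmod1$ are $1/(2k_n)$-separated. So the $i$-th closest to $0$ is
at distance at least $(i-1)/(4k_n)$.

The points with $i\ge2$ therefore contribute $O(\rho\sqrt\mu\log(1/\mu))$ to the
sum. Those with $i=1$ contribute $O(\rho\,k_n^{-1}\log(2k_{n+1}))$, which is
$o(\rho)$ if $\beta=0$. If $N+1=k_n$, we use a single block, and its closest
point $k=0$ does not occur in the sum. Now let $\mu\to0$ and apply
Lemma~\ref{lem:reg}.
\end{proof}

\begin{proposition}\label{prop:upper}
Fix $\epsilon\in(0,1)$. Let $\mathcal F=\mathcal F(\rho)$ be a set of integers in
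$[0,(1-\epsilon)\rho/4]$ whose cardinality is bounded. For $k\in\mathcal F$ put
$r_k^2=|1-q^k|+\|P^\perp\ell_k\|^2$. Then
$\|P^\perp\ell_k\|=O(e^{-c_\epsilon\rho})$ with $c_\epsilon>0$ depending only on
$\epsilon$, and
\[
 \log|D|\le\sum_{k\in\mathcal F}\log r_k^2+o(\rho).
\]
\end{proposition}

\begin{proof}
Setting $y=0$ in \eqref{eq:HH}, we get the generating function of $\ell_k(x)$.
Cauchy's estimate on the circle of radius $e^{-s}$ gives
$|\ell_k(x)|\le C_s\exp(ks-\frac x2\tanh\frac s2)$. A small $s>0$ proves the
first assertion. In particular the Gram matrix of the vectors $g_k=P\ell_k$,
$k\in\mathcal F$, tends to the identity.

From $g_k=\ell_k-P^\perp\ell_k$ and $U\ell_k=q^k\ell_k$ we obtain
\begin{gather*}
 \|(1-A)g_k\|+\|(1-A)^*g_k\|\le Cr_k,\\
 |\langle(1-A)g_k,g_l\rangle|
 \le|1-q^k|\delta_{kl}+6\|P^\perp\ell_k\|\,\|P^\perp\ell_l\|\le Cr_kr_l.
\end{gather*}
Define $X$ by $Xg_k=g_k/r_k$, and $X=1$ on the orthogonal complement of these
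vectors. By the estimates above, $T=X^*(1-A)X$ is bounded uniformly in $\rho$.
The rank of $T-(1-A)$ is bounded too. Hence \eqref{eq:Mirsky} gives
\[
 \log|D|-\sum_{k\in\mathcal F}\log r_k^2=\log|\det T|
 \le\mathcal D_\mu(T)\le\mathcal D_\mu(1-A)+C/\mu,
\]
and Lemma~\ref{lem:reg} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:irrational}}

By Proposition~\ref{prop:det}, $\log\mathcal R=\rho+2\log|D|$.
Since $r_0^2=e^{-\rho}$, Proposition~\ref{prop:upper} with $\mathcal F=\{0\}$
gives $\log\mathcal R\le-\rho+o(\rho)$. Together with
Proposition~\ref{prop:lower}, this shows that the upper limit is $-1$, and that
it is a limit if $\beta=0$.

Let $0<\beta'<\beta$ and $0<\epsilon<1$. There are infinitely many $n$ with
$k_{n+1}\ge e^{\beta'k_n}$. Fix an integer $l\ge\beta'/c_\epsilon$. For these
$n$, take
\[
 \rho=\frac{4lk_n}{1-\epsilon},\qquad\mathcal F=\{0,k_n,2k_n,\dots,lk_n\}.
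\]
Then $r_k^2=O(e^{-\beta'k_n})$ for the nonzero $k\in\mathcal F$, and
Proposition~\ref{prop:upper} gives
\[
 \log\mathcal R\le-\rho-2\beta'lk_n+o(\rho)
 =-\Bigl(1+\frac{(1-\epsilon)\beta'}2\Bigr)\rho+o(\rho).
\]
Letting $\epsilon\to0$ and $\beta'\to\beta$, we obtain the bound for the lower
limit. It shows that the limit does not exist if $\beta>0$.

\end{document}
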